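\documentclass{amsart}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
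\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Realization of higher Whitehead torsion in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hatcher and Wagoner realized every element of $\Wh_2(\pi)$ by a concordance of any given manifold of dimension at least five with fundamental group $\pi$. We prove the rational analogue for all higher $K$-groups of $\ZZ\pi$, on every compact manifold of dimension at least six whose fundamental group satisfies the Farrell--Jones conjecture. No stable range is involved.

This follows from a theorem which holds for every fundamental group. If $M$ is compact and connected, with nonempty boundary and dimension at least three, then the concordance space of $M\times I^2$ maps onto the rational homotopy of the stable concordance space of $M$ in all degrees.
\end{abstract}

\maketitle

\section*{Introduction}

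The link between families of concordances and algebraic $K$-theory was built by J.~Cerf, A.~Hatcher, J.~Wagoner, I.~Volodin, F.~Waldhausen, K.~Igusa and others (\cite{HW}, \cite{W1}, \cite{I1}, \cite{WJR}). It assigns to a $k$-parameter family of concordances of a compact manifold $N$ with fundamental group $\pi$ a \emph{higher Whitehead torsion}. Rationally this is a homomorphism
\[
\pi_k\cC(N)\otimes\QQ\to \ol K_{k+2}(\pi):=\operatorname{coker}\bigl(H_{k+2}(B\pi;\QQ)\to K_{k+2}(\ZZ\pi)\otimes\QQ\bigr).
\]

This paper is about the realization problem: which torsions occur on the given manifold $N$? We have three aims.
\begin{enumerate}
\item Realize torsion in a dimension which does not depend on $k$.
\item Include fundamental groups whose $K$-theory cannot be computed.
\item Carry out the uniqueness argument of Igusa's axiomatic theory \cite{I2} without raising the fiber dimension indefinitely.
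\end{enumerate}
Two classical theorems describe the starting point.

\begin{theorem}[Hatcher, Wagoner \cite{HW}]
If $N$ is connected and $\dim N\ge5$ then $\pi_0\cC(N)\to\Wh_2(\pi)$ is onto.
\end{theorem}

For larger $k$ one constructs concordances of $N\times I^m$ with $m$ large, and brings them back to $N$ by the stability theorem.

\begin{theorem}[Igusa \cite{I1}]
The suspension $\cC(N)\to\cC(N\times I)$ is $k$-connected if $\dim N\ge\max(2k+7,3k+4)$.
\end{theorem}

Better rational results are known for special manifolds. Krannich and Randal-Williams \cite{KRW} computed $\pi_k\cC(D^d)\otimes\QQ$ for $k$ up to about $3d/2$. They found that the rational stable range is exactly $d-4$ when $d>9$, so stability does fail. Goodwillie, Krannich and Kupers \cite{GKK} obtained the same range for simply connected spin manifolds, and Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM} treated solid tori. In all of these results $k$ is bounded by a linear function of the dimension.

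We show that rational realization needs no such bound. Let $\cP(M)=\colim\cC(M\times I^m)$. Our main theorem (Theorem \ref{main}) is the following.

\begin{theorem}
Let $M$ be a compact connected smooth manifold with $\partial M\neq\emptyset$ and $\dim M\ge3$. Then $\pi_k\cC(M\times I^2)\otimes\QQ\to\pi_k\cP(M)\otimes\QQ$ is onto for every $k\ge0$.
\end{theorem}

For higher Whitehead torsion the product factor can be dropped (Theorem \ref{realization}).

\begin{theorem}
Let $N$ be a compact connected smooth manifold with $\dim N\ge6$. If $\pi=\pi_1N$ satisfies the $K$-theoretic Farrell--Jones conjecture then $\pi_k\cC(N)\otimes\QQ\to\ol K_{k+2}(\pi)$ is onto for every $k\ge0$.
\end{theorem}

For example, the rational stable classes of a closed nonpositively curved manifold of dimension at least six, which underlie the calculation of Farrell and Hsiang \cite{FH}, exist on the manifold itself in every degree.

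The plan of the proof comes from \cite{I2}. Igusa shows that an additive invariant which vanishes on $h$-cobordisms depends only on the fiber homotopy type, and then that such an invariant is zero. We apply this reasoning to a stable class which vanishes on the concordances of $M\times I^2$. By additivity it vanishes on the concordances of every codimension zero submanifold. Igusa turns fiber homotopy equivalences into embeddings by general position, which is not available in a fixed dimension. In its place we use the relative formality of the little discs operads. This turns any family of free modules, after a rationally acyclic base change, into a family of open submanifolds of $M\times I^2$. We then compare the compactifications of these open manifolds.

Several other ideas are borrowed. Handlebodies with many trivial handles are the basis of Waldhausen's manifold approach \cite{W1}, and their self-embeddings are used in \cite{KRW}. Formality was applied to embedding calculus in \cite{ALV} and \cite{FTW}. For rationalized presheaves on discs see \cite{KK}. Transporting structure between little discs operads by tensor products is a device of Boavida de Brito and Horel \cite{BH}. Section \ref{sec:monodromy} is a version of the ``center kills'' argument in group homology, and the character calculation in Section \ref{sec:statement} follows L\"uck and Reich \cite{LR}.

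\section{Preliminaries}

Manifolds are smooth, and corners are rounded when necessary. Homology has rational coefficients. Fibers, limits and colimits are meant in the homotopical sense, and categories with mapping spaces are treated as $\infty$-categories.

The concordance group of a compact manifold $M$ is
\[
\cC(M)=\Diff(M\times I\text{ rel }M\times0\cup\partial M\times I).
\]
A codimension zero embedding $\gamma$ induces a homomorphism $\gamma_*$ of concordance groups by extension with the identity. Isotopic embeddings induce homotopic maps of classifying spaces.

Juxtaposition in $I^2$ makes $B\cC(M\times I^2)$ a homotopy associative and commutative $H$-space, and the map to $B\cP(M\times I^2)=B\cP(M)$ is an $H$-map. By the Milnor--Moore theorem the homology of each of these spaces is the free graded commutative algebra on its rational homotopy, which is the space of primitives.

A \emph{rational section} of a map $E\to B$ is a map $\tilde B\to E$ such that the fibers of $\tilde B\to B$ have the rational homology of a point. Rational sections can be pulled back. By pulling back one along the other, rational sections of $E\to B$ and $B\to B'$ give one of $E\to B'$.

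We call a map of connected spaces a \emph{rational isomorphism} if it is an isomorphism on $\pi_1$ and on $\pi_i\otimes\QQ$ for all $i\ge2$.

\begin{lemma}\label{square}
Consider a commutative square of connected spaces
\[
\begin{CD}E@>>>E'\\@VVV@VVV\\B@>>>B'\end{CD}
\]
in which all maps are isomorphisms on $\pi_1$ and the horizontal maps are rational isomorphisms. If $E'\to B'$ has a section then $E\to B$ has a rational section.
\end{lemma}

\begin{proof}
The fiber of $E'\to B'$ is simply connected, because this map is split and an isomorphism on $\pi_1$. So $P=B\times_{B'}E'$ is connected and $P\to E'$ is a rational isomorphism. Hence so is $E\to P$. The fiber of $E\to P$ is also the fiber of the map of universal covers. It is connected and nilpotent with torsion homotopy groups, and therefore rationally acyclic. Pull $E\to P$ back along the section $B\to P$.
\end{proof}

\section{Properties of torsion}

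We list what we need from the theory of smooth torsion. For a space $X$ there is a fibration of infinite loop spaces
\[
Q(X_+)\to A(X)\to\Wh(X)
\]
whose second map is split surjective on homotopy groups \cite{W1}, \cite{WJR}. A fibration $Y\to B$ with homotopy finite fibers, together with a map $Y\to X$, has a characteristic $\chi(Y):B\to A(X)$ given by $b\mapsto[Y_b\sqcup X]$. Let $w(Y):B\to\Wh(X)$ be its image. Both depend only on the fiber homotopy type over $X$.

\subsection{Smooth bundles}\label{smooth}
If $Y\to B$ is a bundle of compact smooth manifolds then $w(Y)$ has a preferred nullhomotopy, which is natural for pull-backs. This is the smooth index theorem of Dwyer, Weiss and Williams \cite[Theorem 8.5]{DWW}. We call it the \emph{smooth nullhomotopy}.

If $w(Y)$ has a second nullhomotopy then the smooth one minus the second is a map $B\to\Omega\Wh(X)$. For connected $B$ we translate it into the base component $\Omega_0\Wh(X)$. The universal $h$-cobordism bundle over $B\cC(M)$ is fiber homotopy trivialized by the inclusion of $M\times0$. So we get the \emph{torsion map}
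\[
\tau:B\cC(M)\to\Omega_0\Wh(M).
\]

\subsection{Stability}\label{stability}
The torsion map is the composite of $B\cC(M)\to B\cP(M)$ with an equivalence $B\cP(M)\simeq\Omega_0\Wh(M)$. This is the stable parametrized $h$-cobordism theorem \cite{W1}, \cite{WJR}. For its formulation in terms of torsion see \cite[Part III]{DWW}.

\subsection{Additivity}\label{additivity}
For a codimension zero embedding $\gamma:M'\to M$ we have $\tau\circ B\gamma_*\simeq\Omega\Wh(\gamma)\circ\tau$. This naturality property is the special case of additivity in which one of the two pieces is a product bundle (compare \cite{BDKW}).

For $j\ge2$ linearization gives $\pi_jA(B\pi)\otimes\QQ\cong K_j(\ZZ\pi)\otimes\QQ$, and hence $\pi_j\Wh(B\pi)\otimes\QQ\cong\ol K_j(\pi)$. The higher Whitehead torsion of the introduction is induced by $\tau$ and the map $N\to B\pi$.

\section{Statement}\label{sec:statement}

We state the main theorem and derive its consequences.

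\begin{theorem}[Main Theorem]\label{main}
Let $M$ be compact and connected with $\partial M\ne\emptyset$ and $\dim M\ge3$. Then
\[
\tau_*:\pi_kB\cC(M\times I^2)\otimes\QQ\to\pi_{k+1}\Wh(M)\otimes\QQ
\]
is onto for all $k\ge1$.
\end{theorem}

By \ref{stability} this is the theorem of the introduction. Taking $M=N\times I$ gives the following.

\begin{cor}\label{three}
For every compact connected manifold $N$ of dimension at least $2$, the map $\cC(N\times I^3)\to\cP(N)$ is onto on all rational homotopy groups.\qed
\end{cor}

\begin{remark}
Some product factor is necessary. The map $\cC(D^n)\to\cC(S^n)$ is an equivalence, whereas for $n\ge2$ the space $\Wh(S^n)$ has more rational homotopy than $\Wh(*)$ by \cite{G1}. We do not know whether the number three in Corollary \ref{three} is optimal.
\end{remark}

\begin{lemma}[thickening lemma]\label{thickening}
Let $N$ be compact and connected of dimension $d\ge6$. Then there are a compact connected $M$ with nonempty boundary and a codimension zero embedding $M\times I^2\to N$ which is an isomorphism on $\pi_1$.
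\end{lemma}

\begin{proof}
Choose a finite $2$-complex $X$ with one vertex and a $\pi_1$-isomorphism $f:X\to N$. We thicken $X$, one cell at a time, to a handlebody $M$ of dimension $n=d-2\ge4$ with a bundle map $TM\oplus\RR^2\to TN$ covering $f$.

Each $1$-handle is twisted or not so that the bundle map extends. The attaching circles of the $2$-cells embed disjointly in the boundary, which has dimension at least $3$. Their normal bundles are trivial since the circles are nullhomotopic in $N$. The obstruction in $\pi_1SO(d)$ to extending the bundle map over a $2$-handle can be removed by changing the framing, since $\pi_1SO(n-2)\to\pi_1SO(d)$ is onto.

Immersion theory now gives an immersion $M\times I^2\to N$. By general position we may assume that it embeds a neighborhood of the $2$-dimensional spine. Shrink $M\times I^2$ into that neighborhood.
\end{proof}

Let $ch:K_j(\ZZ\pi)\otimes\QQ\to HC^-_j(\QQ\pi)$ be the Goodwillie--Jones character.

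\begin{prop}\label{kernel}
Let $N$ be compact and connected with $\dim N\ge6$ and any fundamental group $\pi$. Every element of $\ol K_{k+2}(\pi)$ represented in the kernel of $ch$ is the torsion of an element of $\pi_k\cC(N)\otimes\QQ$.
\end{prop}

\begin{proof}
Take $M$ from Lemma \ref{thickening}. Goodwillie's theorem \cite{G1} (see also \cite[\S3]{LT}) says that
\[
\begin{CD}A(M)@>>>HC^-(\QQ[\Omega M])\\@VVV@VVV\\K(\ZZ\pi)@>>>HC^-(\QQ\pi)\end{CD}
\]
is rationally cartesian in positive degrees. So an element of $\ker ch$ lifts to $\pi_{k+2}A(M)\otimes\QQ$. Its image in $\pi_{k+2}\Wh(M)\otimes\QQ$ is realized on $M\times I^2$ by the main theorem. Extend by the identity to $N$ and use \ref{additivity}.
\end{proof}

Let $C\subset\pi$ be a finite cyclic subgroup with centralizer $Z_C$. The homomorphism $Z_C\times C\to\pi$ gives assembly maps
\begin{equation}\label{assembly}
H_p(BZ_C)\otimes K_q(\ZZ C)\to K_{p+q}(\ZZ\pi)\otimes\QQ,\qquad q\ge-1.
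\end{equation}
The Farrell--Jones conjecture for $K(\ZZ\pi)$ implies that their images span $K_*(\ZZ\pi)\otimes\QQ$. For torsion free $\pi$ it gives $K_*(\ZZ\pi)\otimes\QQ\cong H_*(B\pi)\otimes K_*(\ZZ)$. See \cite{RV} for both statements. The conjecture holds, for example, for hyperbolic groups \cite{BLR} and CAT(0) groups \cite{Weg}.

\begin{theorem}\label{realization}
Let $N$ be compact and connected with $\dim N\ge6$. If $\pi=\pi_1N$ satisfies the Farrell--Jones conjecture for $K(\ZZ\pi)$ then $\pi_k\cC(N)\otimes\QQ\to\ol K_{k+2}(\pi)$ is onto for all $k\ge0$.
\end{theorem}

\begin{proof}
The character commutes with assembly. So its composite with (\ref{assembly}) factors through $H_p(BZ_C)\otimes HC_q^-(\QQ C)$. Since $\QQ C$ is separable, $HC^-_q(\QQ C)=0$ for $q>0$ and $q=-1$. For these $q$ Proposition \ref{kernel} applies. For $q=0$, Swan's theorem says that $K_0(\ZZ C)\otimes\QQ$ is spanned by the free module. So the image of (\ref{assembly}) comes from $H_*(B\pi)$ and is zero in $\ol K_*(\pi)$.
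\end{proof}

Together with Borel's calculation of $K_*(\ZZ)\otimes\QQ$ this gives the following.

\begin{cor}
If in addition $N$ is aspherical then for all $k\geq 0$ the map
\[
\pi_k\cC(N)\otimes\QQ\to\pi_k\cP(N)\otimes\QQ\cong\bigoplus_{j\ge1}H_{k+1-4j}(N)
\]
is onto.\qed
\end{cor}

It remains to prove Theorem \ref{main}. From now on $M$ is as in that theorem, $n=\dim M$, $d=n+2\ge5$ and $\pi=\pi_1M$.

\section{Extension to open manifolds}

By \ref{smooth}, a bundle of compact manifolds cannot carry a nonzero class of $\Wh(M)$. A family of open manifolds can. In this section we introduce such families and the space of their compactifications.

\subsection{Handlebodies}

Fix a closed collar of $\partial M$. In a half ball inside it choose disjoint standard proper discs $\Delta_1,\dots,\Delta_g$ of dimension $n-3$. For $n=3$ these are interior points. Removing open tubular neighborhoods of them gives a manifold $M_g$, which is $M$ with $g$ trivial $2$-handles attached.

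Put $\ol V_g=M_g\times I^2$ and let $V_g=\operatorname{int}M_g\times\RR^2$ be its interior. Let $U$ be the product of $\RR^2$ with the complement of the collar. Then
\[
U\subset V_g\subset V_0
\]
and $U\to V_0$ is an isotopy equivalence. All these manifolds have handle decompositions with indices at most $n-1=d-3$.

Let $\mathbf M$ be the category of factorizations $U\to V\to V_0$ of the inclusion, formed in the category of $d$-manifolds without boundary and embeddings. Let $\mathbf F$ be the category of factorizations of the same map in spaces. This is the category of retractive spaces over $M$, and $V_g$ becomes $Y_g=M\vee\bigvee^gS^2$ in it.

Let $R=\Sigma^\infty_+\Omega M$. The fiberwise suspension spectrum of $Y_g$ is the module $\Sigma^2R^g$. So there are maps
\[
\cM_g:=B\Aut_{\mathbf M}(V_g)\to\cF_g:=B\Aut_{\mathbf F}(Y_g)\to\cG_g:=BGL_g(R).
\]

\begin{theorem}[existence of families]\label{existence}\
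\begin{enumerate}
\item $\pi_0\Map_{\mathbf M}(V_g,V_h)\cong\pi_0\Map_{\mathbf F}(Y_g,Y_h)\cong\Hom_{\ZZ\pi}(\ZZ\pi^g,\ZZ\pi^h)$. In particular $\pi_1\cM_g=\pi_1\cG_g=GL_g(\ZZ\pi)$.
\item The map $\cM_g\to\cG_g$ has a rational section.
\end{enumerate}
\end{theorem}

We postpone the proof to Section \ref{sec:existence}. By part (1), the formula
\[
\Theta_q(\ZZ\pi^g):=H_q(B\cC(\ol V_g))
\]
defines a covariant functor on finitely generated free $\ZZ\pi$-modules. It splits naturally as
\begin{equation}\label{splitting}
\Theta_q=\Theta_q(0)\oplus\ol\Theta_q
\end{equation}
where the first summand is constant and $\ol\Theta_q(0)=0$.

Let $\iota:\cG_g\to A(M)$ send a module to its class, translated into the base component $A(M)_0$. The map $\cG_\infty\to A(M)_0$ is a plus construction \cite{W2}, so its fiber is acyclic. Let $\cY\to\cM_g$ be the universal fibration with fiber $Y_g$, with its retraction to $M$.

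\begin{lemma}\label{characteristic}
Up to homotopy and a constant, $\chi(\cY)$ is the composite $\cM_g\to\cG_g\xrightarrow{\iota}A(M)$.
\end{lemma}

\begin{proof}
Apply the additivity theorem to the natural cofibration sequence $M\sqcup M\to Y\sqcup M\to Y$ of retractive spaces. The first term is constant. The last is the double suspension of a free module, and double suspension induces the identity on $K$-theory.
\end{proof}

\subsection{Compactifications}

Write $\ol V=\ol V_g$ and $Z=\ol V\times I$. Let $e:\ol V\to\partial Z$ be the inclusion of $\ol V\times0$. By isotopy extension its orbit $\Emb^0(\ol V,\partial Z)$ under $\Diff(Z)$ is a union of components of the embedding space, and the homotopy orbit space is
\[
T:=\Emb^0(\ol V,\partial Z)_{h\Diff(Z)}\simeq B\Diff(Z\text{ rel }\ol V\times0)\simeq B\cC(\ol V).
\]
The monoids $\Emb(V_g,V_g)$ and $\Emb(\ol V,\ol V)$ are equivalent, where embeddings need not preserve the boundary. Call an automorphism of $V_g$ in $\mathbf M$ \emph{simple} if its matrix is zero in the Whitehead group of $\pi$.

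\begin{lemma}\label{precomposition}
Precomposition with a simple automorphism $\gamma$ preserves $\Emb^0(\ol V,\partial Z)$. The resulting self-map of $T\simeq B\cC(\ol V)$ is homotopy inverse to $B\gamma_*$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ maps $\ol V$ into its interior. Let $W$ be the closure of $\ol V-\gamma\ol V$. Since $\ol V$ has a spine of codimension at least $3$, the manifold $W$ and both of its ends have fundamental group $\pi$. By excision and duality $W$ is an $h$-cobordism. Its torsion is that of $\gamma$, which is zero.

So $W\times I$ is an $s$-cobordism of dimension $d+1\ge6$ on $\gamma(\partial\ol V)\times I$, relative to the boundary. Its other end is $W\times\partial I\cup\partial\ol V\times I$. By the $s$-cobordism theorem, $Z$ is obtained from $\gamma\ol V\times I$ by adding an external collar along $\gamma(\partial\ol V)\times I$. Let $\ol V'\subset\ol V$ be the complement of an open collar. It follows that there is a diffeomorphism $\psi$ of $Z$ which equals $\gamma\times id$ on $\ol V'\times I$.

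Thus $e\gamma=\psi e$ on $\ol V'$, which proves the first statement. Also $\gamma_*$ is conjugation by $\psi$ on $\cC(\ol V')$. Identify $T$ by restriction with the corresponding space for $\ol V'$. Then $B\gamma_*$ followed by precomposition is induced by the inclusion of $\psi\cC(\ol V')\psi^{-1}$ in the stabilizer of $\psi e|\ol V'$. In the homotopy orbit space this is homotopic to the map induced by the inclusion of $\cC(\ol V')$ in the stabilizer of $e|\ol V'$. That map is the identification $B\cC(\ol V')\simeq T$.
\end{proof}

Let $\cM_g^s$ be the covering space of $\cM_g$ which classifies the simple automorphisms.

\begin{prop}\label{compactification}
There is a fibration $\cT\to\cM^s_g$ with fiber $T\simeq B\cC(\ol V_g)$ with the following properties.
\begin{enumerate}
\item The local system $H_q(T)$ is $\Theta_q(\ZZ\pi^g)$ with its functorial action.
\item The pull-back of $\cY$ to $\cT$ is fiber homotopy equivalent to a bundle of compact smooth manifolds. On the fiber $T$ this is the universal $h$-cobordism bundle with its standard fiber homotopy trivialization.
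\end{enumerate}
\end{prop}

\begin{proof}
Let $\cT$ be the homotopy orbit space of $T$ under precomposition by the simple automorphisms. Lemma \ref{precomposition} gives (1). Precomposition commutes with the action of $\Diff(Z)$, so there is a map $\cT\to B\Diff(Z)$. The embeddings $\ol V\to\partial Z\subset Z$ assemble to a fiber homotopy equivalence from the pull-back of $\cY$ to the bundle with fiber $Z$.
\end{proof}

\section{Computation of monodromy}\label{sec:monodromy}

We do not know the groups $\Theta_q$. However, we can control the eigenvalues of integer matrices on them. In this section we restrict $\Theta_q$ to free abelian groups along $\ZZ\to\ZZ\pi$. Recall that a functor is \emph{polynomial of degree $\le q$} if its $j$th cross effects vanish for all $j>q$. It suffices to test this at $(\ZZ,\dots,\ZZ)$.

\begin{lemma}\label{polynomial}
$\Theta_q$ is polynomial of degree $\le q$.
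\end{lemma}

\begin{proof}
First consider $\Pi_i(\ZZ^j)=\pi_iB\cC(\ol V_j)\otimes\QQ$. For $S\subset\{1,\dots,j\}$ let $\ol V_S$ be obtained from $\ol V_0$ by removing neighborhoods of the discs $\Delta_a\times I^2$ with $a\in S$. The groups $\cC(\ol V_S)$ form a $j$-cube whose maps correspond to coordinate projections. The coordinate inclusions split the cube of homotopy groups. So the $j$th cross effect of $\Pi_i$ at $(\ZZ,\dots,\ZZ)$ is $\pi_{i-1}\otimes\QQ$ of the total fiber.

By isotopy extension this total fiber is the loop space of the total fiber of the $(j-1)$-cube of concordance embedding spaces
\[
S\mapsto CE(\Delta_j\times I^2,\ol V_S),\qquad S\subset\{1,\dots,j-1\}.
\]
Goodwillie's multiple disjunction lemma \cite[Theorem D]{G2} (see also \cite[\S2]{GKK}) concerns disjoint compact proper submanifolds $P,Q_1,\dots,Q_r$ of a $d$-manifold, of dimensions $p,q_a\le d-3$. It says that the cube of spaces of concordance embeddings of $P$ in the complements of unions of the $Q_a$ is $(d-p-2+\sum(d-q_a-2))$-cartesian. All our discs have dimension $d-3$, so our cube is $j$-cartesian. Hence the total fiber of $\cC(\ol V_\bullet)$ is $(j-2)$-connected, and $\Pi_i$ has degree $\le i$.

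Now filter the reduced homology of $B\cC(\ol V_j)$ by the kernels of the iterated reduced coproducts. This filtration is natural, and finite in each degree. Its $s$th quotient embeds in the $s$th tensor power of the primitives. So $\Theta_q$ is built from subfunctors of sums of functors $\Pi_{i_1}\otimes\dots\otimes\Pi_{i_s}$ with $i_1+\dots+i_s=q$. These have degree $\le q$.
\end{proof}

\begin{lemma}\label{matrix}
Let $k\ge1$ and $m=k+1$. There are $u\in SL_m(\ZZ)$ and $f\in\ZZ[t]$ with $f(1)\ne0$ such that
\[
f\bigl(\ol\Theta_q(1\otimes u)\bigr)=0\quad\text{on }\ol\Theta_q(\ZZ^g\otimes\ZZ^m)
\]
for all $g$ and all $q\le k$.
\end{lemma}

\begin{proof}
By Rouch\'e's theorem $t^m-3t^{m-1}-1$ has $m-1$ roots $\lambda_2,\dots,\lambda_m$ in the open unit disc. The remaining root $\lambda_1$ satisfies $\prod|\lambda_a|=1$. The polynomial is irreducible, since a monic integer factor missing $\lambda_1$ would have a nonzero constant term of absolute value less than $1$.

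Suppose that $\prod\lambda_a^{e_a}=\pm1$ with $e_a\ge0$ and $1\le\sum e_a\le k$. Then the exponents are not all equal. After a Galois conjugation $e_1$ is maximal. But then
\[
\Bigl|\prod_a\lambda_a^{e_a}\Bigr|=\prod_{a\ge2}|\lambda_a|^{e_a-e_1}>1,
\]
a contradiction. Let $u$ be the square of the companion matrix and put
\[
f(t)=\prod_{j=1}^k\det(t-u^{\otimes j}).
\]
We have just shown that $f(1)\ne0$.

By Lemma \ref{polynomial} the endomorphism $\ol\Theta_q(1\otimes a)$ is a polynomial of degree $\le k$ in the entries of the integer matrix $a$, without constant term. So it equals $\sum_{j=1}^k\ell_j(a^{\otimes j})$ for some linear maps $\ell_j$. Applying this to the powers of $u$ gives
\[
f\bigl(\ol\Theta_q(1\otimes u)\bigr)=\sum_j\ell_j\bigl(f(u^{\otimes j})\bigr),
\]
which is zero by the Cayley--Hamilton theorem.
\end{proof}

\section{Realization of higher torsion}

We now prove the main theorem, assuming Theorem \ref{existence}. Fix $k\ge1$ and a homomorphism $\phi:\pi_{k+1}\Wh(M)\to\QQ$ which vanishes on the image of $\pi_kB\cC(\ol V_0)$. We must show that $\phi=0$. So we fix $\alpha\in\pi_{k+1}A(M)$, with image $\ol\alpha\in\pi_{k+1}\Wh(M)$, and show that $\phi(\ol\alpha)=0$.

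Let $c\in H^k(\Omega_0\Wh(M))=H^k(B\cP(\ol V_0))$ be the class which equals $\phi$ on spherical classes and vanishes on products for the juxtaposition $H$-space structure.

\begin{lemma}\label{vanishing}
The class $c$ pulls back to zero on $B\cC(\ol V_g)$ for every $g$.
\end{lemma}

\begin{proof}
The group $H_k(B\cC(\ol V_0))$ is spanned by spherical classes and products, and stabilization is an $H$-map. This is the case $g=0$. The general case follows by applying \ref{additivity} to $\ol V_g\subset\ol V_0$.
\end{proof}

\subsection{The difference torsion}

Let $m,u,f$ be as in Lemma \ref{matrix}.

\begin{lemma}\label{base}
There are finite connected complexes $S^k=B_0\subset B_1\subset\dots\subset B_k=B$, a number $g$, a map $\kappa:B\times S^1\to\cG_{gm}$ and a nullhomotopy $h$ of $\iota\kappa$ with the following properties.
\begin{enumerate}
\item Each inclusion $B_{i-1}\subset B_i$ is zero on reduced homology.
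\item The monodromy of $\kappa$ around $S^1$ is $1\otimes u$.
\item On $B_0\times1$ the map $\kappa$ is constant and $h$ represents $m\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\alpha$ gives a map from $S^k$ to $\Omega A(M)$, and so to the fiber of $\cG_\infty\to A(M)_0$. Choose a CW model of this fiber which contains $S^k$ as a subcomplex. Since it is acyclic, it contains finite subcomplexes $B_i$ satisfying (1). By compactness we get a map $\kappa_0:B\to\cG_g$, constant on $B_0$, and a nullhomotopy of $\iota\kappa_0$ which represents $\alpha$ on $B_0$.

Regard $u$ as a loop in $BGL_m(\mathbb S)$, where $\mathbb S$ is the sphere spectrum, and let $\kappa=\kappa_0\otimes u$. The class of $\kappa$ is the product of the classes of $\kappa_0$ and $u$ under the pairing $A(M)\times A(*)\to A(M)$. Since $\pi_1A(*)=K_1(\ZZ)$ and $\det u=1$, the class of $u$ is homotopic, relative to the base point, to the constant $m$. Multiply this homotopy by the one for $\kappa_0$ to get $h$.
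\end{proof}

Pull back the rational section of Theorem \ref{existence} along $\kappa$. We get a map $\tilde B\to B\times S^1$ with rationally acyclic fiber $J$, and a map $\tilde B\to\cM_{gm}$ over $\kappa$. Since $\iota\kappa$ is nullhomotopic, all monodromy matrices are zero in $K_1(\ZZ\pi)$. So this map lifts to $\cM_{gm}^s$. Let $E\to\tilde B$ be the pull-back of $\cT$.

On $E$ the map $w(\cY)$ has two nullhomotopies. One is the smooth nullhomotopy, given by Proposition \ref{compactification}(2). The other is pulled back from $\tilde B$, where it is given by Lemma \ref{characteristic} and $h$. The first minus the second is the \emph{difference torsion}
\[
\theta:E\to\Omega_0\Wh(M).
\]
Let $E_i\subset E$ be the part lying over $B_i\times1$.

\begin{lemma}\label{difference}\
\begin{enumerate}
\item The class $\theta^*c$ is zero on the fiber $T$ of $E\to\tilde B$.
\item There is a class $z\in H_k(E_0)$ with $\langle\theta^*c,z\rangle=\pm m\,\phi(\ol\alpha)$.
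\end{enumerate}
\end{lemma}

\begin{proof}
Along $T$ the second nullhomotopy is constant. So $\theta|T$ is homotopic to the torsion map of $\ol V_{gm}$ followed by the map to $\Omega_0\Wh(M)$. Now (1) follows from Lemma \ref{vanishing}.

Since $\kappa$ is constant on $B_0\times1$, there is a section $S^k=B_0\to E_0$ whose composite to $\cT$ is constant. Along this section the smooth nullhomotopy and the homotopy of Lemma \ref{characteristic} are constant. Only $h$ varies. So $\theta$ takes this section to $\pm m\ol\alpha$, and we let $z$ be its homology class.
\end{proof}

\subsection{Vanishing of the difference torsion}

\begin{lemma}[main lemma]\label{mainlemma}
The image of $H_k(E_0)\to H_k(E)$ is contained in the image of $H_k(T)\to H_k(E)$.
\end{lemma}

\begin{proof}
The fiber $\hat T$ of $E\to B\times S^1$ fibers over $J$ with fiber $T$. The group $\pi_1J$ maps trivially to $\pi_1\cM_{gm}=\pi_1\cG_{gm}$, so it acts trivially on $H_*(T)$. Since $J$ is rationally acyclic, $T\to\hat T$ is a homology isomorphism. Put $P=\ZZ\pi^{gm}$. By Proposition \ref{compactification}(1) and (\ref{splitting}), the $E^2$ term of the Serre spectral sequence of $E_i\to B_i$ is
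\begin{equation}\label{E2}
H_p(B_i;\Theta_q(0))\oplus H_p(B_i;\ol\Theta_q(P)),
\end{equation}
where the first summand has constant coefficients.

Transport around $S^1$ gives a self-equivalence $\mu$ of $E_k$ over $B$. It restricts to each $E_i$, and acts on (\ref{E2}) through the coefficient map $\Theta_q(1\otimes u)$. Consider $f(\mu_*)$ followed by the map induced by $E_{i-1}\subset E_i$. This is a map of spectral sequences. For $p>0$ and $q\le k$ it is zero on (\ref{E2}): the operator $f(\mu_*)$ preserves the decomposition and kills the second summand by Lemma \ref{matrix}, and the inclusion kills the first by Lemma \ref{base}(1).

So this map takes classes of Serre filtration $\le p$ in $H_k(E_{i-1})$ to classes of filtration $\le p-1$ in $H_k(E_i)$, for every $p>0$. Applying it $k$ times, we see that for $x\in H_k(E_0)$ the class $f(\mu_*)^kx\in H_k(E_k)$ has filtration zero. That is, it comes from $H_k(T)$.

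The inclusion $E_k\to E$ is homotopic to its composite with $\mu$. So the image of this class in $H_k(E)$ is $f(1)^k$ times the image of $x$. Since $f(1)\neq0$ the lemma follows.
\end{proof}

By Lemma \ref{mainlemma} and Lemma \ref{difference}(1) we have $\langle\theta^*c,z\rangle=0$. So $\phi(\ol\alpha)=0$ by Lemma \ref{difference}(2). This proves the Main Theorem \ref{main}.

\section{Existence of families}\label{sec:existence}

Here we prove Theorem \ref{existence}. We construct rational sections of $\cF_g\to\cG_g$ and of $\cM_g\to\cF_g$.

\subsection{From modules to fibrations}

Regard a retractive space over $M$ as a functor from $M$ to pointed spaces. Then $Y_g$ is the left Kan extension of $\bigvee^gS^2$ from the base point $x$. Thus
\begin{equation}\label{free}
\Map_{\mathbf F}(Y_g,Y)=(\Omega^2Y(x))^g,\qquad Y_h(x)=\textstyle\bigvee^h\Sigma^2(\Omega M_+).
\end{equation}
The Hurewicz theorem gives the second bijection in Theorem \ref{existence}(1).

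\begin{prop}\label{modules}
The map $\cF_g\to\cG_g$ has a rational section.
\end{prop}

\begin{proof}
Let $Y_g^\QQ$ be the objectwise rationalization of $Y_g$. By (\ref{free}) the map
\begin{equation}\label{linearize}
B\Aut(Y_g^\QQ)\to B\Aut(\Sigma^\infty Y_g^\QQ)
\end{equation}
is an isomorphism on fundamental groups, both being $GL_g(\QQ\pi)$.

By Quillen's equivalence \cite{Q}, the functor $\Sigma^\infty$ from simply connected pointed rational spaces to $1$-connected rational spectra has a right inverse which preserves colimits. It sends a chain complex to the space of the free differential graded Lie algebra on its desuspension. It takes $\Sigma^\infty S^2_\QQ$ to $S^2_\QQ$, and therefore $\Sigma^\infty Y_g^\QQ$ to $Y_g^\QQ$. So (\ref{linearize}) has a section.

Pass to the covering spaces for the subgroup $GL_g(\ZZ\pi)$. By (\ref{free}) and its stable analogue, the maps from $\cF_g$ and $\cG_g$ to these covering spaces are rational isomorphisms. Now apply Lemma \ref{square}.
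\end{proof}

\subsection{Formality}

Let $\sD_j$ be the little $j$-discs operad, with a point in arity zero, and let $\Com$ be the terminal operad. Localization with respect to rational homology preserves finite products, so it can be applied to an operad arity by arity. We denote the result by a superscript $\QQ$. For $j\ge3$ the spaces $\sD_j(r)$ are simply connected and this is the usual rationalization.

\begin{theorem}[Fresse, Willwacher \cite{FW}; see {\cite[\S2.8]{FTW}}]\label{formality}
If $b-a\ge2$ then the standard map $\sD_a\to\sD_b^\QQ$ factors up to homotopy through $\Com$.
\end{theorem}

We need an equivariant version. Let $\Gamma=O(n-1)$ act on the first $n-1$ coordinates.

\begin{lemma}\label{equivariant}
The map $\sD_n\to\sD_d^\QQ$ factors through $\Com$ as a map of $\infty$-operads with $\Gamma$-action.
\end{lemma}

\begin{proof}
The additivity theorem \cite[Theorem 5.1.2.2]{HA} gives equivalences $\sD_{n-1}\otimes\sD_a\simeq\sD_{n-1+a}$. They are induced by taking products of embeddings, so they are $\Gamma$-equivariant and compatible with increasing $a$. Passing to the colimit over $a$ gives $\sD_{n-1}\otimes\Com\simeq\Com$. Tensor the factorization $\sD_1\to\Com\to\sD_3^\QQ$ with $\sD_{n-1}$. We find that
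\[
\sD_n\to\sD_d=\sD_{n-1}\otimes\sD_3\xrightarrow{\ \rho\ }\sD_{n-1}\otimes\sD_3^\QQ
\]
factors equivariantly through $\Com$. It suffices to show that $\rho$ is a homology isomorphism in each arity, since localizing its target then gives $\sD_d^\QQ$.

A map of one-colored operads is a homology isomorphism in each arity if and only if it induces an equivalence between the categories of algebras in rational chain complexes. To see this, compare the two free algebra monads, evaluating on the vector spaces $\QQ^r$ for the converse. So restriction from $\sD_3^\QQ$-algebras to $\sD_3$-algebras is a symmetric monoidal equivalence. Take $\sD_{n-1}$-algebras on both sides. By the universal property of the tensor product the resulting equivalence is restriction along $\rho$.
\end{proof}

\subsection{From fibrations to presheaves}

For an operad $\mathsf P$ with $\Gamma$-action let $\cD(\mathsf P)$ be the category associated to the semidirect product $\mathsf P\rtimes\Gamma$. Its objects are finite sets, and
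\[
\Map(S,S')=\coprod_{v:S\to S'}\Gamma^S\times\prod_{t\in S'}\mathsf P(v^{-1}t).
\]
Then $\cD(\sD_j)$ is the category of finite disjoint unions of copies of $\RR^j$ and embeddings of manifolds with tangential $\Gamma$-structure. The category $\cD(\Com)$ is the full subcategory of finite sets in spaces over $B\Gamma$. We have functors
\[
\cD(\sD_n)\xrightarrow{\nu}\cD(\sD_d)\xrightarrow{\lambda}\cD(\sD_d^\QQ)\xrightarrow{\epsilon}\cD(\Com),
\]
where $\nu$ is the product with $\RR^2$. Lemma \ref{equivariant} gives $s:\cD(\Com)\to\cD(\sD_d^\QQ)$ with
\begin{equation}\label{section}
\epsilon s\simeq id,\qquad\lambda\nu\simeq s\epsilon\lambda\nu.
\end{equation}

A $j$-manifold $V$ with $\Gamma$-structure defines the presheaf $e_V(S)=\Emb^\Gamma(S\times\RR^j,V)$ on $\cD(\sD_j)$. A space $Y$ over $B\Gamma$ defines the presheaf $i_Y(S)=\Map_{B\Gamma}(S,Y)$ on $\cD(\Com)$. The functor $Y\mapsto i_Y$ is fully faithful, being right Kan extension from the full subcategory on the one point set.

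Let $\cO(V)$ be the poset of open subsets of $V$ which are finite disjoint unions of open discs. For a $d$-manifold $V$ and an $n$-manifold $W$ we have
\begin{equation}\label{descent}
\colim_{D\in\cO(V)}e_D\simeq e_V,\qquad\colim_{D\in\cO(V)}i_D\simeq i_V,\qquad\colim_{D\in\cO(W)}e_{D\times\RR^2}\simeq e_{W\times\RR^2},
\end{equation}
and the first two formulas also hold for $W$. Indeed, up to equivalence the values at $S$ are open subsets of a principal $\Gamma^S$-bundle over a configuration space or a cartesian power. The sets $D$ containing a given finite set form a cofiltered poset. So \cite[Theorem A.3.1]{HA} applies.

Write a lower shriek for left Kan extension, and put $e_V'=\lambda_!e_V$. The presheaves $e_D$ and $i_D$ are representable. So (\ref{descent}) gives natural equivalences $\nu_!e_W\simeq e_{W\times\RR^2}$ and $\epsilon_!e'_V\simeq i_V$. Combining these with (\ref{section}) we get
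\begin{equation}\label{homotopytype}
e'_{W\times\RR^2}\simeq s_!i_W,
\end{equation}
naturally in $W$. The right hand side is a functor of the homotopy type of $W$ over $B\Gamma$.

Since $M$ is connected with nonempty boundary, it has a nowhere zero vector field, and so a $\Gamma$-structure. Every object of $\mathbf M$ inherits one from $V_0$. Let $\mathbf M'$ be the category of factorizations of the map of presheaves $e'_U\to e'_{V_0}$, and let $\cM'_g=B\Aut_{\mathbf M'}(e'_{V_g})$. The functors $V\mapsto e'_V$ and $\epsilon_!$ give a factorization $\cM_g\to\cM_g'\to\cF_g$.

\begin{prop}\label{presheaves}
The map $\cM'_g\to\cF_g$ has a section.
\end{prop}

\begin{proof}
The diagram $U\subset V_g\subset V_0$ is the product of $\RR^2$ with a diagram of $n$-manifolds. By (\ref{homotopytype}) the functor $Y\mapsto s_!i_Y$ takes it to $e'_U\to e'_{V_g}\to e'_{V_0}$. So this functor induces a map $\cF_g\to\cM_g'$. Its composite with $\cM'_g\to\cF_g$ is an equivalence because $\epsilon_!s_!\simeq id$.
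\end{proof}

\subsection{From presheaves to manifolds}

Fix $y\in\Map_{\mathbf F}(Y_g,Y_h)$. Let $\Lambda$ and $\Lambda'$ be the fibers over $y$ of $\Map_{\mathbf M}(V_g,V_h)$ and $\Map_{\mathbf M'}(e'_{V_g},e'_{V_h})$.

\begin{prop}\label{manifolds}
The spaces $\Lambda$ and $\Lambda'$ are nonempty and connected. If $g=h$ and $y=id$ then $\Lambda\to\Lambda'$ is an isomorphism on rational homotopy groups.
\end{prop}

\begin{proof}
Put $p_V=\lambda^*e'_V$, and regard $i_V$ as a presheaf on $\cD(\sD_d)$ by restriction. There are natural maps $e_V\to p_V\to i_V$.

\smallskip
\underline{Claim 1}: The map $e_V(S)\to p_V(S)$ is a fiberwise rationalization over $i_V(S)$.

\smallskip
If $V$ is a union of discs then the two fibers are a product of spaces $\sD_d(r)$ and its rationalization. In general, (\ref{descent}) expresses the fibers over a point of $i_V(S)$ as colimits of such fibers. The indexing category consists of the sets $D\in\cO(V)$ together with a lift of the point to $i_D(S)$. It is weakly contractible, again by (\ref{descent}). A colimit of simply connected spaces over a weakly contractible category is simply connected, and its reduced chain complex is the colimit of the reduced chain complexes. The claim follows.

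\smallskip
For $D\in\cO(V_g)$ let $\Phi(D)$ be the fiber of
\[
e_{V_h}(D)\to e_{V_0}(D)\times_{i_{V_0}(D)}i_{V_h}(D)
\]
over the point given by $D\subset V_0$ and $y|D$. Define $\Phi'(D)$ in the same way with $p$ in place of $e$. Both functors take isotopy equivalences to equivalences.

\smallskip
\underline{Claim 2}: $\Lambda$ is a fiber of $\lim_{\cO(V_g)}\Phi\to\lim_{\cO(U)}\Phi$, and similarly for $\Lambda'$ and $\Phi'$.

\smallskip
By (\ref{descent}), $\Map(e_V,F)=\lim_{\cO(V)}F$ for every presheaf $F$. For $F=p_{V'}$ this is $\Map(e'_V,e'_{V'})$, and for $F=i_{V'}$ it is $\Map_{B\Gamma}(V,V')$, both by adjunction. For $F=e_{V'}$ it is $\Emb^\Gamma(V,V')$, provided that $V$ is the interior of a compact handlebody with indices $\le d-3$. This is the convergence theorem of embedding calculus \cite[Corollary 2.5]{GW}, \cite{GK}; the tangential structures make no difference, as spaces of bundle maps are already given by the corresponding limits. Apply these facts to $V=V_g,U$ and $V'=V_h,V_0$, and commute fibers with limits.

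\smallskip
\underline{Claim 3}: If $D$ has at most one component then $\Phi(D)$ and $\Phi'(D)$ are contractible. If $D$ has $r\ge2$ components then the cube formed by $\Phi$ on the unions of these components has $c_r$-connected total fiber, where
\[
c_2=d-1,\qquad c_r=(r-1)(d-2)\quad(r\ge3).
\]
The total fiber for $\Phi'$ is its rationalization.

\smallskip
The first statement holds because $e_V(S)\simeq p_V(S)\simeq i_V(S)$ for $|S|\le1$. Let $t_r(V)$ be the total fiber of the $r$-cube of ordered configuration spaces of $V$. For $r\ge2$ the cubes given by $i_V$ and by the powers of $V$ are cartesian. So the total fiber for $\Phi$ is the fiber of $t_r(V_h)\to t_r(V_0)$.

Now $t_r(V)$ is the total fiber of the $(r-1)$-cube obtained by deleting points from $V$. That cube is strongly cocartesian and its maps are $(d-1)$-connected. So $t_r(V)$ is $(r-1)(d-2)$-connected by \cite[Theorem 2.3]{G3}. The map $t_r(V_h)\to t_r(V_0)$ is onto on homotopy groups, since its composite with $t_r(U)\to t_r(V_h)$ is an equivalence. (Base points do not matter, as the configuration spaces are connected.) Hence its fiber is also $(r-1)(d-2)$-connected. For $r=2$ we gain one more degree, because
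\[
\pi_{d-1}t_2(V)=\pi_d(V,V-pt)=\ZZ\pi
\]
for both $V=V_h$ and $V=V_0$.

The space $\Phi(D)$ is the fiber of a map between two $(d-2)$-connected spaces, namely the fibers of $e_V(D)\to i_V(D)$ for $V=V_h,V_0$. So by Claim 1, $\Phi'(D)$ is its rationalization. The iterated fibers of the cube are built from the total fibers just estimated, so they are simply connected. Therefore rationalization commutes with forming the total fiber.

\smallskip
Define $\Lambda_r$ and $\Lambda_r'$ as in Claim 2, using only the sets $D$ with at most $r$ components. Then $\Lambda=\lim\Lambda_r$ and $\Lambda_1\simeq*$, and likewise for $\Lambda'$.

\smallskip
\underline{Claim 4}: For $r\ge2$ all fibers of $\Lambda_r\to\Lambda_{r-1}$ and $\Lambda'_r\to\Lambda'_{r-1}$ are $\max(0,r-3)$-connected, with abelian fundamental groups. The maps between corresponding fibers are isomorphisms on rational homotopy groups.

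\smallskip
We use Weiss' classification of homogeneous functors \cite[Theorem 8.5 and \S9]{We}. It identifies such a fiber with a space of sections of a fibration over the space of unordered $r$-point configurations in $V_g$. The fiber of this fibration is the total fiber of Claim 3. The sections are prescribed near the fat diagonal and on the configurations contained in $U$.

Since $d\ge3$, local systems on the configuration space extend $\Sigma_r$-equivariantly over $V_g^r$. By excision the obstruction groups are the equivariant cohomology groups of $(V_g^r,\nabla\cup U^r)$, where $\nabla$ is the fat diagonal. These depend only on the homotopy type of $(V_g,U)$. Replace that pair by $(X\vee\bigvee^gS^2,X)$, with $X$ a finite complex of dimension $\le d-3$. Since $2\le d-3$, we get a finite free relative $\Sigma_r$-complex of dimension at most
\[
\delta_r=2+(r-1)(d-3).
\]
So the section space is $(c_r-\delta_r)$-connected, and its next homotopy group is a single cohomology group. We have $c_2-\delta_2=0$, and $c_r-\delta_r=r-3$ for $r\ge3$. The cohomology of a finite complex commutes with tensoring the coefficients with $\QQ$. So the last statement follows by comparing the spectral sequences which compute the homotopy of the two section spaces from the obstruction groups.

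\smallskip
By Claim 4 the spaces $\Lambda$ and $\Lambda'$ are nonempty and connected, and each of their homotopy groups is attained at a finite stage. If $y=id$ then they are monoids. So their fundamental groups are abelian, and hence so are the quotients $\pi_1\Lambda_r$ and $\pi_1\Lambda'_r$. The five lemma and induction on $r$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Part (1) holds because every $\Lambda$ is nonempty and connected. Proposition \ref{manifolds} also shows that $\cM_g$, $\cM'_g$ and $\cF_g$ have the same fundamental group, and that $\cM_g\to\cM_g'$ is a rational isomorphism. By Proposition \ref{presheaves} we may apply Lemma \ref{square} with $B=B'=\cF_g$. So $\cM_g\to\cF_g$ has a rational section. Together with Proposition \ref{modules} this proves part (2).
\end{proof}

\begin{thebibliography}{BDKW}

\bibitem[ALV]{ALV} G. Arone, P. Lambrechts and I. Voli\'c, \emph{Calculus of functors, operad formality, and rational homology of embedding spaces}, Acta Math. 199 (2007).

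\bibitem[BDKW]{BDKW} B. Badzioch, W. Dorabia\l a, J. R. Klein and B. Williams, \emph{Equivalence of higher torsion invariants}, Adv. Math. 226 (2011).

\bibitem[BLR]{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008).

\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{On the formality of the little disks operad in positive characteristic}, J. London Math. Soc. 104 (2021).

\bibitem[DWW]{DWW} W. Dwyer, M. Weiss and B. Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).

\bibitem[FH]{FH} F. T. Farrell and W. C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. 32 (1978).

\bibitem[FTW]{FTW} B. Fresse, V. Turchin and T. Willwacher, \emph{On the rational homotopy type of embedding spaces of manifolds in $\RR^n$}, arXiv:2008.08146.

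\bibitem[FW]{FW} B. Fresse and T. Willwacher, \emph{The intrinsic formality of $E_n$-operads}, J. Eur. Math. Soc. 22 (2020).

\bibitem[G1]{G1} T. Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. 124 (1986).

\bibitem[G2]{G2} T. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 431 (1990).

\bibitem[G3]{G3} T. Goodwillie, \emph{Calculus II: analytic functors}, $K$-Theory 5 (1992).

\bibitem[GK]{GK} T. Goodwillie and J. R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem[GKK]{GKK} T. Goodwillie, M. Krannich and A. Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.

\bibitem[GW]{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).

\bibitem[HW]{HW} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6 (1973).

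\bibitem[I1]{I1} K. Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).

\bibitem[I2]{I2} K. Igusa, \emph{Axioms for higher torsion invariants of smooth bundles}, J. Topol. 1 (2008); arXiv:math/0503250.

\bibitem[KK]{KK} M. Krannich and A. Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).

\bibitem[KRW]{KRW} M. Krannich and O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$}, arXiv:2109.03500.

\bibitem[LT]{LT} M. Land and G. Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[LM]{LM} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.

\bibitem[LR]{LR} W. L\"uck and H. Reich, \emph{Detecting $K$-theory by cyclic homology}, Proc. London Math. Soc. 93 (2006).

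\bibitem[Lu]{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Q]{Q} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969).

\bibitem[RV]{RV} H. Reich and M. Varisco, \emph{Algebraic $K$-theory, assembly maps, controlled algebra, and trace methods}, in: Space--Time--Matter, De Gruyter, 2018.

\bibitem[W1]{W1} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, CMS Conf. Proc. 2 (1982).

\bibitem[W2]{W2} F. Waldhausen, \emph{Algebraic $K$-theory of spaces}, Lecture Notes in Math. 1126 (1985).

\bibitem[WJR]{WJR} F. Waldhausen, B. Jahren and J. Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Studies 186 (2013).

\bibitem[Weg]{Weg} C. Wegner, \emph{The $K$-theoretic Farrell--Jones conjecture for CAT(0)-groups}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem[We]{We} M. Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).

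\end{thebibliography}

\end{document}
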